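\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Hyp}{\mathbb H}

\title{Non-positive curvature that cannot\\ be made negative}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In every dimension $n\geq 4$ we construct a closed, locally CAT(0) manifold with hyperbolic fundamental group which carries no locally CAT($-1$) metric.
The obstruction comes from torsion-free hyperbolic groups which act geometrically on CAT(0) square complexes, but on no CAT($-1$) space of dimension below a prescribed bound.
\end{abstract}

\section{Introduction}

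\subsection{Main result}

Let $M$ be a closed Riemannian surface of non-positive curvature. Then either $M$ is flat, or a conformal change makes its curvature negative.
For a closed, locally CAT(0) manifold of any dimension there is a similar obstruction to negative curvature, namely a flat plane in the universal cover.
Such a plane exists exactly if the fundamental group is not Gromov hyperbolic.
Up to dimension three this is the only obstruction, by geometrization.
There is also no local obstruction. Lytchak and Stadler proved that CAT(0) spaces can be deformed conformally \cite{LS}, and that near any point an upper curvature bound can be improved to a negative one \cite{LS2}.
We show that from dimension four on there is nevertheless a global obstruction. It applies to all changes of the metric, conformal or not, and however singular.

By a \emph{flat triangle} we mean an isometrically embedded copy of a non-degenerate solid Euclidean triangle.

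\begin{theorem}\label{thm:main}
For every $n\geq 4$ there exists a closed, locally CAT(0) $n$-manifold $M$ with hyperbolic fundamental group which admits no locally CAT($-1$) metric.
In fact, every closed, locally CAT(0) manifold homotopy equivalent to $M$ contains a flat triangle.
\end{theorem}

The flat triangle is forced by a two-dimensional subgroup of $\pi_1(M)$, which does so in all spaces of bounded dimension.

\begin{theorem}\label{thm:group}
For every $k\geq 1$ there exists a finite, non-positively curved square complex whose fundamental group $\Gamma$ is hyperbolic and has the following property.
If a hyperbolic group containing $\Gamma$ acts geometrically on a CAT(0) space $Y$ of dimension at most $k$, then $Y$ contains a flat triangle.
In particular, $\Gamma$ acts geometrically on no CAT($-1$) space of dimension at most $k$.
\end{theorem}

Gromov asked whether every hyperbolic group acts geometrically on a CAT($-1$) space, see \cite{G} and \cite{DS}, Question W.
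The recent counterexample \cite{OAI} does not act geometrically on any CAT(0) space, so it does not distinguish between the two curvature bounds.
The closest predecessor of Theorem \ref{thm:group} is due to Brady and Crisp \cite{BC}. They found a hyperbolic group for which the least dimension of a CAT(0) model is two and the least dimension of a CAT($-1$) model is three.
Their obstruction uses the local structure of two-dimensional spaces. Theorem \ref{thm:group} shows that the gap is unbounded, and this leaves enough room to pass to closed manifolds.
Locally CAT(0) manifolds without \emph{Riemannian} metrics of non-positive curvature are well known, see \cite{DJ}, \cite{St}. Those obstructions concern smoothness and do not apply to singular metrics.

The usual source of flat pieces, the flat torus theorem, is not available for hyperbolic groups.
Another approach is to average comparison inequalities over the relators of a random group, as in \cite{Grw}, \cite{IN} and \cite{OAI}.
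But these averages come with an error term, and here no error is allowed. Indeed, on the scale of the generators, the curvature of a CAT($-1$) model may be arbitrarily close to zero.

We therefore count relators instead of averaging over them. Our group has random relators of length four, and every relator determines a quadrilateral in $Y$.
The sum of the scalar products at the four corners of such a quadrilateral is non-negative. It can vanish only if the quadrilateral is degenerate or spans a flat triangle.
We choose the base point by a majority vote among the generators, following an idea of Greenberg \cite{Gr}.
For this base point the analogous sum is non-positive for a definite fraction of \emph{all} words of length four.
The main step is to transfer this statement to the relators, although $Y$ is chosen after them. This is done with Helly's theorem and a sampling lemma from linear programming \cite{GW}.
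All errors in this step affect the number of quadrilaterals that we find, and none affects the inequality that they satisfy.

Let us point out what is not proved here.

\begin{itemize}
\item The group in Theorem \ref{thm:group} depends on $k$. We do not decide whether every hyperbolic CAT(0) group acts geometrically on a CAT($-1$) space of some dimension.
\item The locally CAT(0) metric that we construct on $M$ is singular. It is glued from products of Euclidean and hyperbolic pieces.
\end{itemize}

\subsection{Structure of the paper}

Section 2 contains an inequality for quadrilaterals and the two lemmas in which the dimension bound enters.

In Section 3 we construct the square complexes and prove Theorem \ref{thm:group}.

In Section 4 we embed a given square complex into a closed manifold of any dimension $n\geq 4$ without creating flat planes, and deduce Theorem \ref{thm:main}.

\section{Metric geometry}

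\subsection{Basics and notation}

Our references for CAT(0) spaces are \cite{BH} and \cite{S}. Distances are written as $|x,y|$, and $[x,y]$ is the geodesic from $x$ to $y$.
Dimension means covering dimension. Metrics on manifolds are length metrics which induce the given topology.
An action is \emph{geometric} if it is an isometric, properly discontinuous and cocompact action on a proper space.
A group acting geometrically on a CAT(0) space is hyperbolic if and only if the space contains no flat plane, \cite{BH}, Theorem III.H.1.5.

Let $Y$ be a complete CAT(0) space. The displacement function $d_v(y):=|y,vy|$ of an isometry $v$ is convex.
Finitely many weighted points of $Y$ have a \emph{barycenter}. It lies in their closed convex hull, depends continuously on the weights and satisfies Jensen's inequality for continuous convex functions, \cite{S}, Section 6.

For $p,q\neq y$ we set
\[\langle p,q\rangle_y:=|y,p|\cdot|y,q|\cdot\cos\angle_y(p,q).\]
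If $p_\varepsilon\in[y,p]$ denotes the point at distance $\varepsilon\cdot|y,p|$ from $y$, then the first variation formula, \cite{BH}, Corollary II.3.6, reads
\begin{equation}\label{eq:first}
|p_\varepsilon,q|^2-|y,q|^2=-2\varepsilon\,\langle p,q\rangle_y+o(\varepsilon).
\end{equation}

The next lemma is our way to detect flat triangles.

\begin{lemma}\label{lem:quad}
Let $Y$ be a CAT(0) space without flat triangles. Let $p_i$, $i\in\mathbb Z/4$, be the vertices of a quadrilateral in $Y$ with sides of positive length, and assume
\[S:=\sum_i\langle p_{i-1},p_{i+1}\rangle_{p_i}\leq 0.\]
Then opposite sides have equal length, and at some vertex one of the two adjacent sides is contained in the other.
\end{lemma}

\begin{proof}
Angles do not exceed comparison angles, hence
\begin{equation}\label{eq:corner}
2\,\langle p_{i-1},p_{i+1}\rangle_{p_i}\geq|p_{i-1},p_i|^2+|p_i,p_{i+1}|^2-|p_{i-1},p_{i+1}|^2.
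\end{equation}
We sum over $i$ and apply Reshetnyak's quadruple inequality, \cite{S}, Proposition 2.4, to obtain
\[S\geq\sum_i|p_i,p_{i+1}|^2-|p_1,p_3|^2-|p_2,p_4|^2\geq\big(|p_1,p_2|-|p_3,p_4|\big)^2.\]
The same holds for the other pair of opposite sides. Thus $S=0$, opposite sides have equal length, and \eqref{eq:corner} is an equality for every $i$.
So each of the four angles equals its comparison angle.
By the flat triangle lemma, \cite{BH}, Proposition II.2.9, each of them is $0$ or $\pi$.
Since $S=0$, one of the comparison angles is $0$. At this vertex the shorter side is contained in the longer one.
\end{proof}

\subsection{Spaces of finite dimension}

In this subsection $Y$ is a proper CAT(0) space of dimension at most $k$.

The first lemma will provide the base point. The first half of its proof adapts Greenberg's theorem on majority rules \cite{Gr} to CAT(0) spaces.

\begin{lemma}\label{lem:center}
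Let $V=V^{-1}$ be a set of $N$ isometries of $Y$. Say that a point $z$ \emph{beats} a point $y$ if $d_v(z)<d_v(y)$ for more than $\frac{k}{k+1}N$ elements $v\in V$.
Assume that some point $o$ beats all points outside a bounded set.
Then there is a point $y\in Y$ such that for all $x,x'\in Y$ at least $\frac{N}{2k+2}$ elements $v\in V$ satisfy
\begin{equation}\label{eq:balance}
|x,vy|^2+|x',v^{-1}y|^2\geq 2\,|y,vy|^2.
\end{equation}
\end{lemma}

\begin{proof}
Choose a closed ball $B$ around $o$ such that $o$ beats all points of the bounding sphere.
Suppose that every point of $B$ is beaten by a point of $B$.
Then there are a finite open cover $\{U_i\}$ of $B$, points $z_i\in B$ and sets $A_i\subset V$ with $|A_i|>\frac{k}{k+1}N$, such that $d_v(z_i)<d_v(y)$ for all $y\in U_i$ and $v\in A_i$.
After refining the cover, no point lies in more than $k+1$ of the sets $U_i$.

A subordinate partition of unity is a continuous map $\psi$ from $B$ to a simplex $\Delta$. The barycenter of the points $z_i$ defines a continuous map $\beta:\Delta\to B$.
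By Brouwer's theorem $\psi\circ\beta$ has a fixed point, so there is $y\in B$ with $y=\beta(\psi(y))$.
At most $k+1$ of the weights $\psi_i(y)$ are positive, and the corresponding sets $A_i$ have a common element $v$. Jensen's inequality gives the contradiction
\[d_v(y)\leq\sum_i\psi_i(y)\,d_v(z_i)<d_v(y).\]

Hence some $y\in B$ is not beaten by any point of $B$. It does not lie on the bounding sphere.
If some $z\in Y$ were to beat $y$, then by convexity so would all points of $[y,z]\setminus\{y\}$, and some of them lie in $B$. Thus no point of $Y$ beats $y$.

Now suppose that for some $x,x'$ fewer than $\frac{N}{2k+2}$ elements satisfy \eqref{eq:balance}.
Then there are more than $\frac{k}{k+1}N$ elements $v$ such that \eqref{eq:balance} fails for both $v$ and $v^{-1}$.
Let $u$ be the midpoint of $[x,x']$ and let $z$ be the midpoint of $[u,y]$.
For such $v$, adding the two strict inequalities and using the convexity of squared distances yields
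\[|u,vy|^2+|u,v^{-1}y|^2<2\,|y,vy|^2.\]
Since $vz$ is the midpoint of $[vy,vu]$, we get
\[d_v(z)\leq\tfrac12\big(|u,vy|+|y,vu|\big)=\tfrac12\big(|u,vy|+|u,v^{-1}y|\big)<d_v(y).\]
So $z$ beats $y$, a contradiction.
\end{proof}

Helly's theorem holds in $Y$: finitely many closed convex subsets have a common point if any $k+1$ or fewer of them do, see \cite{K}, \cite{I}.
We use it to replace many points of $Y$ by few points which lie in almost the same convex sets.
The proof is an instance of the sampling lemma of G\"artner and Welzl \cite{GW}.

\begin{lemma}\label{lem:sample}
Let $H$ and $V$ be finite non-empty sets. For $b\in H$ and $v\in V$ let $C(b,v)\subset Y$ be closed and convex.
Assume that $\bigcap_v C(b,v)\neq\emptyset$ for every $b$, and that for every $v$ there are at most $l$ different sets among the $C(b,v)$.
Then for every integer $r\geq 1$ there is a map $x:H\to Y$ with at most $(rl+1)^k$ values, such that $x(b)\notin C(b,v)$ holds for at most $\frac kr\,|H|\,|V|$ pairs $(b,v)$.
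\end{lemma}

\begin{proof}
Fix $o\in Y$. For a finite family $\mathcal A$ of closed convex sets with non-empty intersection, let $P(\mathcal A)$ be the unique point of the intersection closest to $o$. For the empty family this point is $o$.

There is a subfamily $\mathcal A_0\subset\mathcal A$ with at most $k$ members and $P(\mathcal A_0)=P(\mathcal A)$.
Otherwise, a closed ball around $o$ of radius less than $|o,P(\mathcal A)|$ would meet the intersection of any $k$ or fewer members.
By Helly's theorem it would meet $\bigcap\mathcal A$, which is impossible.
Note that every family between $\mathcal A_0$ and $\mathcal A$ has the same closest point.

Choose $v_0,\dots,v_r\in V$ independently and uniformly, and set
\[x(b):=P\big(C(b,v_1),\dots,C(b,v_r)\big).\]
Each $x(b)$ is determined by at most $k$ sets out of a list of at most $rl$ sets. Hence $x$ has at most $(rl+1)^k$ values.

Fix $b$ and let $\mathcal A$ be the family $(C(b,v_j))_{0\leq j\leq r}$.
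If the $j$-th member does not belong to $\mathcal A_0$, then the closest point of the other $r$ members is $P(\mathcal A)$ and lies in $C(b,v_j)$.
This applies to all but at most $k$ indices $j$. By symmetry, the probability of $x(b)\notin C(b,v_0)$ is at most $\frac{k}{r+1}$.
Summing over $b$ shows that some choice of $v_1,\dots,v_r$ has the required property.
\end{proof}

\section{Square complexes}

\subsection{Generalities}

Throughout this section we fix $k\geq 1$ and set
\[\alpha:=\frac1{30k},\qquad c:=\frac1{2k+2},\qquad\gamma:=\frac{c^2}5,\qquad m:=90k.\]
The number $N$ is even and sufficiently large. How large it has to be, as well as all implicit constants, will depend on $k$ only.

Let $H$ and $V$ be disjoint sets of $N$ \emph{letters}, each consisting of $N/2$ generators and their inverses.
By a \emph{word} we mean an expression $w=hvh'v'$ with $h,h'\in H$ and $v,v'\in V$. Its \emph{corners} are the four pairs
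\begin{equation}\label{eq:corners}
(h^{-1},v),\quad(h',v^{-1}),\quad(h'^{-1},v'),\quad(h,v'^{-1})
\end{equation}
in $H\times V$.

\begin{definition}\label{def:structured}
Consider a partition of $H$ into at most $N^{1/3}$ classes, and write $[b]$ for the class of $b$.
Suppose that a subset $E(B,B')\subset V$ is given for every ordered pair of classes. Then the set of all words $hvh'v'$ with
\[v\in E\big([h^{-1}],[h']\big)\quad\text{and}\quad v'\in E\big([h'^{-1}],[h]\big)\]
is called \emph{structured}.
\end{definition}

\subsection{Random relators}

We use a variant of the square model of random groups \cite{Od}, at a density slightly below $1/2$.

\begin{lemma}\label{lem:random}
There is a set $R$ of words with the following properties.
\begin{enumerate}
\item[1.)] Every word in $R$ involves four different generators, and two different words in $R$ have at most one generator in common.
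\item[2.)] For $j\leq m^2$, any $j$ different words in $R$ together involve at least $(2+\alpha)j$ generators.
\item[3.)] Every structured set with at least $\gamma N^4$ elements contains at least $\frac\gamma3N^{2-\alpha}$ words from $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Select each of the $N^4$ words independently with probability $p=N^{-2-\alpha}$.

The expected number of sets of $j\leq m^2$ selected words which involve exactly $g$ generators is $O(N^gp^j)$.
This tends to zero if $g<(2+\alpha)j$. So the selected words satisfy 2.) with probability tending to one.

There are at most $N^{N/3}\cdot2^{N\cdot N^{2/3}}\leq 4^{N^{5/3}}$ structured sets.
By Chernoff's inequality, a fixed set of at least $\gamma N^4$ words contains fewer than $\frac\gamma2N^{2-\alpha}$ selected ones with probability at most $\exp(-\frac\gamma8N^{2-\alpha})$.
Since $2-\alpha>5/3$, with probability tending to one this happens for no structured set of that size.

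Finally, discard every selected word which repeats a generator or shares two generators with another selected word.
The expected number of discarded words is $O(N^3p+N^6p^2)=O(N^{2-2\alpha})$.
By Markov's inequality it is less than $\frac\gamma6N^{2-\alpha}$ with probability tending to one. The remaining words form the required set $R$.
\end{proof}

We fix such a set $R$ and call its elements \emph{relators}. Let $K$ be the corresponding presentation complex, built from Euclidean unit squares, and let $\Gamma:=\pi_1(K)$.

\begin{lemma}\label{lem:hyperbolic}
The complex $K$ is non-positively curved, and $\Gamma$ is torsion-free and hyperbolic.
The letters represent pairwise different non-trivial elements of $\Gamma$, and the generators in $V$ are a basis of a free subgroup.
\end{lemma}

\begin{proof}
The link of the vertex of $K$ is a bipartite graph on $H\sqcup V$ whose edges are the corners of the relators.
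By 1.) it has no multiple edges. So its girth is at least four, and the universal cover $\tilde K$ is CAT(0).
In particular, $\Gamma$ is torsion-free, and $\tilde K$ has neither loops nor multiple edges.
A reduced product of letters from $V$ defines a local geodesic in $\tilde K$, so it is non-trivial unless it is empty.

It remains to exclude flat planes. We count as in \cite{Ol}.
A flat plane in $\tilde K$ is a union of squares, so it contains an $m\times m$ grid.
Let $w_1,\dots,w_s$ be the relators which occur in this grid, ordered such that their multiplicities satisfy $m_1\geq\dots\geq m_s$. Set $m_{s+1}:=0$.
Call a generator of $w_i$ \emph{new} if it occurs in none of $w_1,\dots,w_{i-1}$, and let $n_i$ be the number of new generators of $w_i$. By 2.),
\[\sum_im_in_i=\sum_j(m_j-m_{j+1})(n_1+\dots+n_j)\geq(2+\alpha)\sum_j(m_j-m_{j+1})\,j=(2+\alpha)m^2.\]
The left hand side counts the pairs formed by a square of the grid and one of its sides whose generator is new for the relator of this square.
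No relator repeats a generator, so adjacent squares carry different relators.
Hence each of the $2m(m+1)$ edges of the grid is counted at most once. This gives $\alpha m\leq2$, whereas $\alpha m=3$.
\end{proof}

\subsection{Sums over corners}

The following proposition is the main step. Note that the inequality in its conclusion has no error term.

\begin{proposition}\label{prop:key}
Let $Y$ be a proper CAT(0) space of dimension at most $k$. Let $g_v$, $v\in V$, be continuous convex functions on $Y$ such that for all $x,x'\in Y$ the inequality
\[g_v(x)+g_{v^{-1}}(x')\geq0\]
holds for at least $cN$ letters $v\in V$. Let $z_b$, $b\in H$, be arbitrary points of $Y$. Then more than $6N^{3/2}$ relators $w$ satisfy
\begin{equation}\label{eq:key}
\sum_{(b,v)\ \text{corner of}\ w}g_v(z_b)\geq0.
\end{equation}
\end{proposition}

\begin{proof}
Set $a(b,v):=g_v(z_b)$ and
\[\eta:=N^{-2\alpha},\qquad r:=\lceil N^{3\alpha}\rceil,\qquad l:=\lceil N^{5\alpha}\rceil.\]

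\emph{Step 1: rounding.}
For each $v\in V$, order $H$ by increasing values of $a(\cdot,v)$ and cut it into consecutive blocks $I^v_1,\dots,I^v_l$ of at most $2N/l$ elements each.
Let $\bar a(b,v)$ be the maximum of $a(\cdot,v)$ on the block containing $b$.
Call a pair $(b,b')\in H\times H$ \emph{ambiguous for $v$} if
\[a(b,v)+a(b',v^{-1})<0\leq\bar a(b,v)+\bar a(b',v^{-1}).\]
Suppose that $I^v_i\times I^{v^{-1}}_j$ contains an ambiguous pair. Then for $d\geq1$ the sum $a(b,v)+a(b',v^{-1})$ is non-negative on $I^v_{i+d}\times I^{v^{-1}}_{j+d}$.
So for each value of $i-j$ at most one such product contains ambiguous pairs. Therefore, for every $v$,
\begin{equation}\label{eq:ambiguous}
\#\{\text{pairs ambiguous for }v\}\leq2l\cdot(2N/l)^2\leq8N^{2-5\alpha}.
\end{equation}

\emph{Step 2: the partition.}
The closed convex set $C(b,v):=\{x\in Y\,:\,g_v(x)\leq\bar a(b,v)\}$ contains $z_b$, and for fixed $v$ there are at most $l$ such sets.
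Let $x:H\to Y$ be the map given by Lemma \ref{lem:sample}.
Its fibers partition $H$ into at most $(rl+1)^k\leq N^{9\alpha k}\leq N^{1/3}$ classes. Write $x_B$ for the value of $x$ on the class $B$.
Call $(b,v)$ \emph{exceptional} if $g_v(x(b))>\bar a(b,v)$. There are at most $kN^{2-3\alpha}$ exceptional pairs.

For a class $B$ and $v\in V$, let $t(B,v)$ be the $\lceil\eta|B|\rceil$-th smallest of the numbers $a(b,v)$, $b\in B$, counted with multiplicity.
Thus at least $\eta|B|$ elements $b\in B$ satisfy $a(b,v)\leq t(B,v)$, and fewer than $\eta|B|$ satisfy $a(b,v)<t(B,v)$. Define
\[E(B,B'):=\{v\in V\,:\,t(B,v)+t(B',v^{-1})\geq0\},\]
and let $W$ be the structured set given by these data.

\emph{Step 3: the set $W$ is large.}
Call a triple $(B,v,B')$ \emph{bad} if
\[t(B,v)+t(B',v^{-1})<0\leq g_v(x_B)+g_{v^{-1}}(x_{B'}).\]
We claim that
\begin{equation}\label{eq:bad}
\sum_{(B,v,B')\ \text{bad}}|B|\,|B'|\leq(4k+32)\,N^{3-\alpha}.
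\end{equation}
Let $\mathcal P$ be the set of pairs $(B,v)$ such that $(b,v)$ is exceptional for more than $\eta|B|/2$ elements $b\in B$. Then
\[\sum_{(B,v)\in\mathcal P}|B|\leq\frac2\eta\cdot kN^{2-3\alpha}=2kN^{2-\alpha}.\]
So the triples with $(B,v)\in\mathcal P$ or $(B',v^{-1})\in\mathcal P$ contribute at most $4kN^{3-\alpha}$ to \eqref{eq:bad}.
For any other bad triple, at least $\eta|B|/2$ elements $b\in B$ satisfy
\[a(b,v)\leq t(B,v)\quad\text{and}\quad g_v(x_B)\leq\bar a(b,v),\]
and at least $\eta|B'|/2$ elements $b'\in B'$ satisfy the corresponding inequalities for $v^{-1}$.
Every pair $(b,b')$ of such elements is ambiguous for $v$.
By \eqref{eq:ambiguous} these triples contribute at most $N\cdot4\eta^{-2}\cdot8N^{2-5\alpha}=32N^{3-\alpha}$. This proves \eqref{eq:bad}.

By assumption, for all classes $B,B'$ at least $cN$ letters $v$ satisfy $g_v(x_B)+g_{v^{-1}}(x_{B'})\geq0$.
Each of them lies in $E(B,B')$ or gives a bad triple.
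So \eqref{eq:bad} implies $|E([b],[b'])|\geq cN/2$ for all but $O(N^{2-\alpha})$ pairs $(b,b')$. Hence
\[|W|\geq\big(N^2-O(N^{2-\alpha})\big)\cdot(cN/2)^2\geq\gamma N^4.\]

\emph{Step 4: conclusion.}
By Lemma \ref{lem:random}, the set $W$ contains at least $\frac\gamma3N^{2-\alpha}$ relators.
Fewer than $\eta N^2=N^{2-2\alpha}$ pairs $(b,v)$ satisfy $a(b,v)<t([b],v)$, and each pair is a corner of at most one relator.
We remove these relators. If $hvh'v'\in W$ is one of the remaining relators, then
\[a(h^{-1},v)+a(h',v^{-1})\geq t([h^{-1}],v)+t([h'],v^{-1})\geq0,\]
and in the same way $a(h'^{-1},v')+a(h,v'^{-1})\geq0$. So it satisfies \eqref{eq:key}.
The number of remaining relators is at least $\frac\gamma3N^{2-\alpha}-N^{2-2\alpha}>6N^{3/2}$.
\end{proof}

\subsection{Flat triangles}

\begin{proof}[Proof of Theorem \ref{thm:group}]
We take $K$ and $\Gamma$ as in Lemma \ref{lem:hyperbolic}.
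Let a hyperbolic group $G\supset\Gamma$ act geometrically on a CAT(0) space $Y$ of dimension at most $k$, and suppose that $Y$ contains no flat triangle.
Being torsion-free, $\Gamma$ acts freely on $Y$.

Fix $o\in Y$. For $u,v\in V$ with $u\neq v^{\pm1}$, the closed convex set $\{d_u\leq d_u(o)\}\cap\{d_v\leq d_v(o)\}$ is bounded.
Otherwise it would contain a ray, and $u$ and $v$ would fix a common point of $\partial_\infty Y=\partial_\infty G$.
But stabilizers of boundary points in a hyperbolic group are virtually cyclic, \cite{GH}, Chapter 8, while $u$ and $v$ generate a free group of rank two.
Hence, at every point $y$ outside a bounded set, $d_v(o)<d_v(y)$ holds for at least $N-2>\frac k{k+1}N$ letters $v\in V$.

So Lemma \ref{lem:center} applies and provides a point $y$. By \eqref{eq:balance}, the convex functions
\[g_v(x):=|x,vy|^2-|y,vy|^2\]
satisfy the assumption of Proposition \ref{prop:key}.

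A relator $w=hvh'v'$ defines the quadrilateral with vertices $y$, $hy$, $hvy$, $hvh'y$.
Moving each vertex back to $y$ and comparing with \eqref{eq:corners}, we see that the sum in Lemma \ref{lem:quad} equals
\[S(w)=\sum_{(b,u)\ \text{corner of}\ w}\langle by,uy\rangle_y.\]
Let $z_b\in[y,by]$ be the point at distance $\varepsilon\cdot|y,by|$ from $y$.
By \eqref{eq:first}, the sum in \eqref{eq:key} is $-2\varepsilon S(w)+o(\varepsilon)$.
We choose $\varepsilon>0$ so small that it is negative for each of the finitely many relators with $S(w)>0$.
Then Proposition \ref{prop:key} shows that more than $6N^{3/2}$ relators satisfy $S(w)\leq0$.

We now bound the number of these relators from above. Call $|y,sy|=|y,s^{-1}y|$ the \emph{length} of the letter $s$.
If $S(w)\leq0$, then by Lemma \ref{lem:quad} some corner of $w$ consists of letters $s$ and $t$, in some order, with $sy\in[y,ty]$.
Moreover, the letter $s'$ of $w$ opposite to $s^{\pm1}$ has the same length as $s$.
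By Lemma \ref{lem:random}, each of the pairs $(s,t)$ and $(s,s')$ determines $w$.

If at most $\sqrt N$ letters have the same length as $s$, we use $(s,s')$. There are at most $2N\cdot\sqrt N$ such pairs.
Otherwise, the length of $s$ is one of at most $2\sqrt N$ values, and we use $(s,t)$.
The point $sy$, and hence the letter $s$, is determined by $t$ and by the length of $s$. So there are at most $2N\cdot2\sqrt N$ such pairs.
Altogether, at most $6N^{3/2}$ relators satisfy $S(w)\leq0$. This contradiction proves the theorem.
\end{proof}

\section{Closed manifolds}

In this section $K$ is any finite, connected, non-positively curved square complex, and $n\geq4$.
We combine the idea of relative hyperbolization, see \cite{Hu} and \cite{DJW}, with the hyperbolic building block of Charney and Davis \cite{CD}.

\subsection{Completing the links to spheres}

After cutting the squares of $K$ into sufficiently small ones, we may assume that all cells are embedded and that any two cells are disjoint or intersect in a common face.
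If two cells $\sigma,\tau$ lie in a common cell, then $\sigma\vee\tau$ denotes the smallest such cell.
A cell $\sigma$ containing the vertex $x$ defines a simplex $\sigma_x$ in the link of $x$. This simplex is empty if $\sigma=\{x\}$.
We regard the empty set as a simplex of every simplicial complex, and write $*$ for the join.

\begin{lemma}\label{lem:links}
There is a finite flag complex $T$, covered by full subcomplexes $T_\sigma$ indexed by the cells of $K$, with the following properties.
\begin{enumerate}
\item[1.)] If $\sigma$ and $\tau$ lie in a common cell, then $T_\sigma\cap T_\tau=T_{\sigma\vee\tau}$. Otherwise $T_\sigma$ and $T_\tau$ are disjoint.
\item[2.)] For every vertex $x$ of $K$, the complex $\Sigma_x:=\bigcup_{\sigma\ni x}\sigma_x*T_\sigma$ is flag and is a PL sphere of dimension $n-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in the PL category. Orient the cells of $K$ and denote incidence numbers by $[\,\cdot:\cdot\,]$.
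For a square $\tau$, let $T_\tau$ be an oriented $(n-3)$-sphere.
For an edge $e$, let $T_e$ be an oriented $(n-2)$-sphere from which the interiors of disjoint balls have been removed, one for each square $\tau\supset e$.
Identify the corresponding boundary component with $T_\tau$ by a homeomorphism of degree $[\tau:e]$.

Let $x$ be a vertex. Every square $\tau\ni x$ has two edges $e,e'$ at $x$, and $[\tau:e][e:x]=-[\tau:e'][e':x]$.
So $F_x:=\bigcup_{e\ni x}T_e$ is a closed manifold, and multiplying the orientation of $T_e$ by $[e:x]$ orients it.
Let $A_x$ be the union of the joins $\sigma_x*T_\sigma$ over all edges and squares $\sigma\ni x$.
Cutting the edges of the link of $x$ at their midpoints cuts $A_x$ into cones over $(n-2)$-spheres, one for each edge $e\ni x$.
These balls are glued along disjoint discs in their boundaries, and $\partial A_x=F_x$.
Thus $A_x$ is an orientable $(n-1)$-manifold built from $0$-handles and $1$-handles, so it embeds into $S^{n-1}$.
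Let $T_x$ be the closure of the complement. Then $\partial T_x=F_x$, and $\Sigma_x=A_x\cup T_x$ is a sphere.

Let $T$ be the polyhedron obtained by attaching all $T_x$ to $\bigcup_eT_e$ along the $F_x$.
Each $T_\sigma$ is the disjoint union of the interiors of the manifolds $T_\tau$ with $\tau\supset\sigma$. This gives 1.).
Triangulate $T$ such that all $T_\sigma$ are subcomplexes, and pass to the barycentric subdivision. Then $T$ is flag and the $T_\sigma$ are full.

Consider pairwise adjacent vertices of $\Sigma_x$. The link of $x$ in $K$ is flag, so those vertices which belong to it span a simplex $\sigma_x$.
By 1.) the others lie in $T_\sigma$, where they span a simplex. Hence $\Sigma_x$ is flag.
\end{proof}

By 1.), for every non-empty simplex $\rho$ of $T$ there is a cell $\tau(\rho)$ of $K$ such that
\begin{equation}\label{eq:cell}
\rho\in T_\sigma\quad\Longleftrightarrow\quad\sigma\subset\tau(\rho).
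\end{equation}

\subsection{The manifold}

Let $U$ be the vertex set of $T$ and $d:=|U|$.
By \cite{CD}, Corollary 6.2, there is a compact hyperbolic $d$-manifold $X$ with corners whose faces are totally geodesic, intersect orthogonally, and form a poset isomorphic to the poset of faces of the $d$-cube. The faces need not be connected.
We label the $d$ pairs of opposite facets by the elements of $U$.
The \emph{type} $\rho(p)\subset U$ of a point $p\in X$ is the set of labels which do not occur on a facet through $p$. The vertices of $X$ are the points of empty type.

In the hyperboloid model of $\Hyp^d$, with coordinates $z_0$ and $z_u$, $u\in U$, a neighborhood of $p$ in $X$ is isometric to a neighborhood of $(1,0,\dots,0)$ in
\[\{z\in\Hyp^d\,:\,z_u\geq0\ \text{for all}\ u\notin\rho(p)\}.\]
Here the point $z$ has type $\rho(p)\cup\{u:z_u>0\}$.

For $q\in K$ let $\sigma(q)$ be the smallest cell containing $q$. The set
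\[\{(q,p)\in K\times X\,:\,\rho(p)\ \text{is a simplex of}\ T_{\sigma(q)}\}\]
is compact and contains $K\times\{p_0\}$ for every vertex $p_0$ of $X$. Fix such a vertex and let $M$ be the component containing $K\times\{p_0\}$.
We equip $M$ with the length metric induced by the product metric.

\begin{lemma}\label{lem:manifold}
The space $M$ is a closed $n$-manifold and is locally CAT(0).
\end{lemma}

\begin{proof}
Let $(q,p)\in M$, $\sigma=\sigma(q)$ and $\rho=\rho(p)$. Near this point, $M$ is the union of the \emph{pieces}
\begin{equation}\label{eq:piece}
\big(\R^{\dim\sigma}\times[0,\infty)^{\dim\sigma'-\dim\sigma}\big)\times\{z\in\Hyp^d: z_u=0\ \text{for}\ u\notin\rho',\ z_u\geq0\ \text{for}\ u\in\rho'\setminus\rho\},
\end{equation}
where $\sigma'\supset\sigma$, $\rho'\supset\rho$ and $\rho'\in T_{\sigma'}$.
Let $x$ be a vertex of $\sigma$ and let $\Lambda$ be the link of the simplex $\sigma_x*\rho$ in $\Sigma_x$.
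The pieces correspond to the simplices of $\Lambda$, and the coordinates required to be non-negative correspond to the vertices of $\Lambda$.
For a subcomplex $\Lambda'\subset\Lambda$, let $Z(\Lambda')$ be the union of the corresponding pieces, with its length metric.

By Lemma \ref{lem:links}, $\Lambda$ is a flag sphere of dimension $n-1-j$, where $j=\dim\sigma+|\rho|$.
The space $Z(\Lambda)$ is homeomorphic to the product of $\R^j$ and the cone over $\Lambda$, hence to $\R^n$.

To see that $Z(\Lambda)$ is CAT(0), we follow the proof of the flag condition by gluing, compare \cite{AKP}.
For a vertex $a$ of $\Lambda'$, let $\Lambda'-a$ be the full subcomplex on the other vertices.
In each piece, consider the nearest point projection onto the face where the coordinate of $a$ vanishes.
It multiplies the other coordinates by positive factors. So these projections fit together to a $1$-Lipschitz retraction $Z(\Lambda')\to Z(\Lambda'-a)$, and $Z(\Lambda'-a)$ is isometrically embedded in $Z(\Lambda')$.

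We show by induction on the number of vertices that $Z(\Lambda')$ is CAT(0) for every full subcomplex $\Lambda'\subset\Lambda$.
If $\Lambda'$ is a simplex, then $Z(\Lambda')$ is a convex subset of the product of a Euclidean and a hyperbolic space.
Otherwise, being flag, $\Lambda'$ has two non-adjacent vertices $a,b$.
Then $Z(\Lambda')$ is glued from the CAT(0) spaces $Z(\Lambda'-a)$ and $Z(\Lambda'-b)$ along the closed convex subset $Z(\Lambda'-a-b)$.
Reshetnyak's gluing theorem, \cite{BH}, Theorem II.11.1, completes the induction.
\end{proof}

The retractions in this proof also show that every piece is convex in $Z(\Lambda)$.

\subsection{Flat planes}

\begin{proposition}\label{prop:flats}
The group $\pi_1(M)$ contains $\pi_1(K)$. If $\pi_1(K)$ is hyperbolic, then so is $\pi_1(M)$.
\end{proposition}

\begin{proof}
The map $(q,p)\mapsto(q,p_0)$ retracts $M$ onto a copy of $K$. This gives the first statement.

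Suppose that $\pi_1(M)$ is not hyperbolic. Then there is a locally isometric embedding $\varphi=(\varphi_1,\varphi_2):\R^2\to M\subset K\times X$.

Tile $\R^2$ by small squares, each of which is mapped isometrically into one of the local models $Z(\Lambda)$.
The preimages of the relative interiors of the pieces partition such a square into finitely many convex sets.
The closures of those with interior points cover the square. They are convex polygons, since any two of them are separated by a line.
We obtain a locally finite tiling of $\R^2$ by convex polygons, each of which is mapped isometrically into a single piece \eqref{eq:piece}.

A tangent plane to the product of a Euclidean and a hyperbolic space has zero curvature only if its projection to the hyperbolic factor has dimension at most one.
So on every polygon the map $\varphi_2$ is an affine function followed by a geodesic of $X$.

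Assume that $\varphi_2$ is not constant on some polygon $Q$.
Choose a line $L\subset\R^2$ which meets the interior of $Q$, avoids the vertices of all polygons, and intersects $Q$ in a level set of $\varphi_2|_Q$.
Let $p$ be the value of $\varphi_2$ on $L\cap Q$. It is an inner point of the geodesic segment $\varphi_2(Q)$.
Hence $\rho:=\rho(p)$ is not empty, and all points of a short subsegment $J$ around $p$ have type $\rho$.

Let $z$ be a point where $L$ passes from $Q$ into the next polygon $Q'$.
Near $z$ the two polygons meet along a segment transversal to $L$, and $\varphi_2$ is not constant on this segment.
Therefore the geodesics $\varphi_2(Q)$ and $\varphi_2(Q')$ coincide near $p$.
By \eqref{eq:cell}, a neighborhood of $z$ is mapped by $\varphi$ into the Euclidean box $\tau(\rho)\times J\subset M$.
A local geodesic of $M$ which lies in this box is a straight segment, so $\varphi$ is affine near $z$.
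It follows that $\varphi_2$ is not constant on $Q'$, and that $L\cap Q'$ is its level set with value $p$.

Continuing along $L$ in both directions, we find that $\varphi_2=p$ on all of $L$.
Thus $\varphi(L)$ is a local geodesic of infinite length in the Euclidean cube $\tau(\rho)\times\{p\}$, which is impossible.

Hence $\varphi_2$ is constant on every polygon, and therefore on $\R^2$.
Its value $p$ must have empty type, since otherwise the image of $\varphi$ would again lie in a single cube.
So $K\times\{p\}\subset M$, and $\varphi_1$ maps lines to local geodesics of $K$, preserving arc length.
Then $\varphi_1$ lifts to a flat plane in the universal cover of $K$, and $\pi_1(K)$ is not hyperbolic.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $n\geq4$. Let $K$ be the square complex given by Theorem \ref{thm:group} for $k=n$, and let $M$ be the space constructed from $K$ in this section.
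By Lemma \ref{lem:manifold}, $M$ is a closed, locally CAT(0) $n$-manifold.
By Proposition \ref{prop:flats}, the group $\pi_1(M)$ is hyperbolic and contains $\Gamma=\pi_1(K)$.

Let $M'$ be any closed, locally CAT(0) manifold homotopy equivalent to $M$.
Its universal cover is a CAT(0) space of dimension $n$ on which $\pi_1(M)$ acts geometrically.
By Theorem \ref{thm:group} it contains a flat triangle, and a sufficiently small triangle inside this one embeds isometrically into $M'$.
In particular, $M'$ is not locally CAT($-1$).
\end{proof}

\end{document}
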